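\documentclass[12pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Fou}{{\mathcal F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fo}{{\mathfrak o}}
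\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\supp}{supp}

\title[The Gan--Gross--Prasad conjecture in positive characteristic]{The Gan--Gross--Prasad conjecture for $(\Un_{n+1},\Un_n)$ over a global field of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a separable quadratic extension of global function fields of any characteristic. We study the periods over $\Un(n)$ of cusp forms on $\Un(n)\times\Un(n+1)$. We prove that if the Rankin--Selberg $L$-function of a Hermitian parameter is non-zero at the center, then some cusp form with this parameter has a non-zero period, and conversely. The main step is the existence of Jacquet--Rallis smooth transfer over local fields of positive characteristic.
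\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $E/F$ be a separable quadratic extension of global fields of positive characteristic, possibly $2$. Let $\A$ and $\A_E$ be their rings of adeles, let $\eta$ be the quadratic character attached to $E/F$, and write $[G]=G(F)\bs G(\A)$. A Hermitian space $W$ of dimension $n\geq1$ defines the groups
$$H_W=\Un(W)\subset G_W=\Un(W)\times\Un(Ee\oplus W),$$
where $e$ is a unit vector orthogonal to $W$ and the embedding is diagonal. The \emph{period} of a cusp form $\varphi$ on $[G_W]$ is $\cP(\varphi)=\int_{[H_W]}\varphi$.

A \emph{Hermitian parameter} of rank $m$ is a representation of $\GL_m(\A_E)$ parabolically induced from pairwise non-isomorphic unitary cuspidal representations $\tau_i$ of groups $\GL_{m_i}(\A_E)$, each of which is conjugate self-dual and $\eta^{m-1}$-distinguished. The last condition means that the functions $\varphi\cdot\eta^{m-1}\circ\det$ on $\GL_{m_i}(\A)$, for $\varphi\in\tau_i$, are $\A^\times$-invariant, and that one of them has non-zero integral over $\A^\times\bs[\GL_{m_i}]$. It amounts to a pole of an Asai $L$-function (see \cite{Fl}).

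We aim at the following theorem. It is the global Gan--Gross--Prasad conjecture \cite[Conjecture 24.1]{GGP} for these groups, in the form which is proved for number fields in \cite{BCZ}.

\begin{theorem}\label{goal}
Let $\Pi_n$ and $\Pi_{n+1}$ be Hermitian parameters of ranks $n$ and $n+1$, and put $\Pi=\Pi_n\boxtimes\Pi_{n+1}$. Then the two conditions below are equivalent.
\begin{enumerate}
\item $L(\frac12,\Pi_n\times\Pi_{n+1})\neq0$.
\item For some $W$, there is a cuspidal representation $\pi$ of $G_W(\A)$ on which $\cP$ is non-zero, and whose base change is $\Pi$ at almost all places.
\end{enumerate}
\end{theorem}

We derive it from a local result, the smooth transfer conjecture of Jacquet and Rallis \cite{JR}. The definition of matching is recalled in Section \ref{groups}.

\begin{theorem}\label{transfer}
Let $E/F$ be a separable quadratic extension of non-archimedean local fields of any characteristic. Every Schwartz function on $\GL_n(E)\times\GL_{n+1}(E)$ matches a pair of Schwartz functions on the two groups $G_W(F)$, and every such pair is obtained in this way.
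\end{theorem}

\emph{Remarks.}
\begin{enumerate}
\item Our main contribution is the implication $(1)\Rightarrow(2)$, together with Theorem \ref{transfer}. The opposite implication comes out of the same identity, and we include it to complete the statement.
\item There are no local hypotheses, $\Pi$ need not be cuspidal, and no endoscopic classification is assumed. We do not address the Ichino--Ikeda formula.
\item The idea behind Theorem \ref{transfer} is taken from Mezer's proof of multiplicity one in positive characteristic \cite{Me1}. There, Harish-Chandra descent is replaced by non-linear automorphisms which move the support of a distribution.
\end{enumerate}

\subsection{Sketch of Proof}
The Cayley transform turns Theorem \ref{transfer} into a comparison of orbital integrals on $X=\gl(V)\times V\times V^*$ and on the spaces $Y_W=\Herm(W)\times W$. Let $\xi$ be a distribution, say on $X$, which kills every function that has a transfer. We have to show that $\xi=0$.

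Induction on $n$ gives $\phi v=0$ at every point $(A,v,\phi)$ of the support. In characteristic $0$ one continues by descent to semisimple elements, which breaks down when $A$ has inseparable eigenvalues. We use instead the maps
$$\nu_\lambda(A,v,\phi)=(A+\lambda v\otimes\phi,v,\phi),\qquad \rho_g(A,v,\phi)=(A,v,\phi\,(g\bar g)(A)).$$
They have counterparts on $Y_W$ with the same effect on invariants, so they respect transfer. So does the Fourier transform in $(v,\phi)$. The maps $\rho_g$ now force $\phi A^kv=0$ for all $k$.

At the corresponding point of \cite{Me1}, the distribution is odd under transposition, and this is what finally kills it. We have no such sign. As a substitute we show that $\xi$ is \emph{fixed} by every $\nu_\lambda$, because all the distributions in question have the same homogeneity. We then pass to the largest conjugacy class of $A$ in the support. Over it, $\xi$ is a Haar measure on a Lagrangian subspace attached to $A$. Invariance under $\nu_\lambda$ makes it a Haar measure along the nilradical of the stabilizer of this Lagrangian as well. The resulting measure has the wrong modulus character.

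For Theorem \ref{goal} we compare the Jacquet--Rallis trace formulas. We take a test function with regular support at one split place, so that nothing has to be truncated. This loses nothing, since the relative character of a unitary principal series is locally integrable. We isolate $\Pi$ by a single Hecke operator. This is possible even when $\Pi$ lies in the continuous spectrum, because it is a reduced isolated point of the conjugate self-dual locus.

\subsection{Related Results}
Over number fields, Theorem \ref{goal} was proved by W.~Zhang \cite{Zh} under local hypotheses, in \cite{BLZZ} for cuspidal $\Pi$, and in \cite{BCZ} in general. All of these rest on Zhang's proof of Theorem \ref{transfer} in characteristic $0$, which uses Luna slices, a local trace formula and an uncertainty principle of Aizenbud \cite{Aiz}. From \cite{Zh} we keep the plan of studying the annihilator of the transferable functions by Fourier transform. We know of no published proof of Theorem \ref{transfer} in positive characteristic, or of $(1)\Rightarrow(2)$ over function fields, for general $n$.

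The fundamental lemma is due to Yun \cite{Yun} in large positive characteristic and to Beuzart-Plessis \cite{BP} for all $p$-adic fields. Bartling and Ito \cite{BI} point out that their method of close fields carries it to every positive characteristic. We reprove it by the argument of \cite{BP}, and claim no novelty for it.

The maps $\nu_\lambda$ go back to \cite{AGRS}. The maps $\rho_g$, the stratification and Lemma \ref{block} are adapted from \cite{Me1}; unitary versions in odd characteristic are in \cite{Me2}. Isolation by Hecke operators is modelled on \cite{YZ,BLZZ}. The discreteness of the contribution of $\Pi$ was found in \cite{BCZ} by analytic means. The unfolding in Proposition \ref{nonzero} follows \cite{JLR}, and Lemma \ref{testfn} plays the role of the appendix of Ichino and Zhang to \cite{Zh}.

\section{Preliminaries}
\subsection{Distributions}
Here $F$ is a non-archimedean local field with a non-trivial additive character $\psi$. For an $l$-space $Z$, as in \cite{BZ}, we write $\Sc(Z)$ for the Schwartz functions and $\Sc^*(Z)$ for the distributions. If a group $H$ acts on $Z$, then $\Sc^*(Z)^{H,\chi}$ consists of those $\xi$ with $\xi(f\circ h^{-1})=\chi(h)\xi(f)$.

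\begin{theorem}[Localization principle, {\cite[1.4]{Ber}}]\label{Loc}
Let $Z\to T$ be a continuous map of $l$-spaces. A non-zero weakly closed $\Sc(T)$-submodule of $\Sc^*(Z)$ contains a non-zero element supported in a single fiber.
\end{theorem}

\begin{theorem}[Frobenius descent, {\cite[1.5]{Ber}}]\label{Frob}
Let $Q$ be a closed subgroup of a second countable unimodular $l$-group $H$. Let $\delta_Q(x)$ be the factor by which conjugation by $x$ multiplies Haar measure on $Q$. Let $Z\to H/Q$ be a continuous equivariant map, with fiber $Z_0$ over the base point. Then
$$\xi(f)=\int_{H/Q}\chi(h)\,\beta\big((f\circ h)|_{Z_0}\big)$$
defines a bijection between $\xi\in\Sc^*(Z)^{H,\chi}$ and $\beta\in\Sc^*(Z_0)^{Q,\chi\delta_Q}$, and $\supp\beta=Z_0\cap\supp\xi$.
\end{theorem}
The formula shows that this bijection commutes with restriction to invariant open sets, with equivariant homeomorphisms over $H/Q$, and with equivariant partial Fourier transforms along the fibers.

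\begin{notation}\label{herm}
Let $K$ be a separable quadratic extension of $F$ or $F\times F$. Let $W$ be a free $K$-module of rank $n$ with a non-degenerate Hermitian form. We write $\Herm(W)$ for the self-adjoint operators, and $ww^*$ for the operator $u\mapsto\langle u,w\rangle w$. For $T\in\Herm(W)$ put $q_T(w)=\langle Tw,w\rangle$, and let $q=q_1$. The Fourier transform on $W$, or on $Z\times W$, with kernel $\psi(\mathrm{tr}_{K/F}\langle u,w\rangle)$ and self-dual measure is denoted by $\Fou$.

If $K=F\times F$, then $W=V\oplus V^*$, $\Un(W)=\GL(V)$ and $\Herm(W)=\gl(V)$. For $w=(v,\phi)$ we have $q(w)=\phi v$ and $ww^*=v\otimes\phi$.
\end{notation}

For invertible $T$, Weil's formula \cite[Th\'eor\`eme 2]{We} holds in every characteristic and reads
\begin{equation}\label{Weil}
\Fou(\psi\circ q_T)=\gamma(q_T)\,|\det T|^{-1}\,\psi\circ q_{-T^{-1}},\qquad|\gamma(q_T)|=1.
\end{equation}
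Here $\det T\in F$ is the determinant over $K$. If $K$ is a field, then $\gamma(q_T)=\eta_{K/F}(\det T)\gamma(q)$, by diagonalization and \cite[Lemma 1.2]{JL}.

The next result is due to Rallis and Schiffmann \cite{RS}. We give a proof which covers characteristic $2$.

\begin{theorem}\label{RS}
Let $\xi\in\Sc^*(Z\times W)$, and suppose that $\xi$ and $\Fou\xi$ are supported in $\{q=0\}$. Then $\Fou\xi=\gamma(-q)\xi$, and for the homothety of $W$ by $t\in F^\times$,
$$\xi(f\circ t)=\gamma(-tq)\gamma(-q)^{-1}|t|^{-n}\xi(f).$$
\end{theorem}
\begin{proof}
Put $m_a=\psi\circ aq$ and $f=\Fou(m_af_0)$, where $a\neq0$ and $f_0$ is any test function. Convolution in $W$ gives $f_0*m_a=m_a\cdot(f\circ(-a))$. We apply $\Fou\xi$ to both sides and use \eqref{Weil}. Since every $m_b$ fixes $\xi$ and $\Fou\xi$, we get
$$(\Fou\xi)(f\circ(-a))=\gamma(aq)|a|^{-n}\xi(\Fou f_0)=\gamma(aq)|a|^{-n}\xi(f).$$
Take $a=-1$, and then $a=-t$.
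\end{proof}

\subsection{Representations}
Now $E/F$ is global. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$, with $\ell$ different from the characteristic, and list the results that we quote.

\begin{enumerate}
\item[(F1)] For a connected reductive group $M$, the cuspidal functions on $[M]$ of a given level are supported in a fixed set which is compact modulo the center (Harder, see \cite[I.2.9]{MW}).
\item[(F2)] Cuspidal representations of $\GL_m(\A_E)$ with central character of finite order correspond bijectively to irreducible $m$-dimensional $\ell$-adic Galois representations with determinant of finite order. Their local components are tempered \cite[VI.9, VI.10]{LL}.
\item[(F3)] To a cuspidal representation $\pi$ of a unitary group one can attach a semisimple $\ell$-adic Galois representation of $E$, which corresponds to the base change of $\pi$ at almost all places \cite[Section 12]{VL}. At every split place $v$, its semisimplified restriction is the parameter of the supercuspidal support of $\pi_v$ (\cite{GL}, \cite[Theorems A and C]{LH}). This last sentence is needed only for $(2)\Rightarrow(1)$.
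\item[(F4)] Over any non-archimedean local field, an irreducible representation of $\GL_n\times\GL_{n+1}$ has at most one $\GL_n$-invariant linear form, up to a scalar (\cite{AAG}, see also \cite{Me1}).
\item[(F5)] An irreducible generic representation $\pi$ of $\GL_m$ over a local field contains the representation $\pi^0$ of the mirabolic subgroup which is compactly induced from the Whittaker character. No non-zero linear form on $\pi^0$ is invariant under the unipotent radical of a proper standard parabolic subgroup \cite[Section 5]{BZ}.
\item[(F6)] For tempered $\pi_n\boxtimes\pi_{n+1}$, the integrals $\int_{N_n\bs\GL_n}\cW(h)|\det h|^sdh$ of its Whittaker functions continue holomorphically to $s=0$, and so does $L(s+\frac12,\pi_n\times\pi_{n+1})$. For unramified data the two agree \cite{JPSS}.
\end{enumerate}
We denote the value at $s=0$ in (F6) by $Z(\cW)$. This is a $\GL_n$-invariant form, and by (F5) it is non-zero on $\pi_n\otimes\pi_{n+1}^0$.

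Conjugate self-dual cuspidal representations have central characters of finite order. So $\Pi$ is irreducible, generic and everywhere tempered.

The places of $E$ which are split over $F$ have density one. By Chebotarev's theorem, the Frobenius traces of distinct irreducible Galois representations are therefore linearly independent as functions on any cofinite set of such places. An arbitrary cuspidal representation is a twist of one as in (F2), so it has a Galois representation as soon as its Satake parameters are $\ell$-adic units. It follows that \emph{the cuspidal support of $\Pi$ is determined by its Satake parameters at almost all split places}.

\section{Reduction to a Local Problem}
Let $E/F$ be local, and let $V=F^n$. The group $\GL(V)$ acts on $X=\gl(V)\times V\times V^*$. For a Hermitian space $W$ of dimension $n$ over $E$, the group $\Un(W)$ acts on $Y_W=\Herm(W)\times W$.

Let $B_n$ be the set of pairs $(p,\sigma)$, where $p\in F[x]$ is monic of degree $n$ and $\sigma$ is a linear form on $F[x]/p$. The coefficients of $p$ and the values $\sigma(x^i)$, $0\leq i<n$, identify it with $F^{2n}$. With $\ch$ denoting the characteristic polynomial, put
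\begin{align*}
\inv(A,v,\phi)&=(\ch A,\ h\mapsto\phi h(A)v),\\
\inv(A,w)&=(\ch A,\ h\mapsto\langle h(A)w,w\rangle).
\end{align*}
We call $(p,\sigma)$, and any point above it, \emph{regular} if the bilinear form $\sigma(gh)$ is non-degenerate. On $X$ this means that $v$ and $\phi$ are both cyclic for $A$. A regular point of $X$ is uniquely isomorphic to the triple $(x,1,\sigma)$ on $F[x]/p$. A regular point of $Y_W$ is uniquely isomorphic to the pair $(x,1)$ on $E[x]/p$, with the Hermitian form $\sigma(g\bar h)$. So above a regular $b\in B_n$ there is one free orbit in $X$, and one free orbit in $Y_W$ for exactly one $W$. This holds over global fields too.

Put $\omega(A,v,\phi)=\eta(\det(v,Av,\dots,A^{n-1}v))$ on $X$, and $\omega=1$ on $Y_W$. For a Schwartz function $f$ on one of these spaces and a regular $b$, let
$$\Orb(f)(b)=\int(\omega f)(hy)\,dh,\qquad\inv y=b.$$
The integral is over $\GL(V)$ or $\Un(W)$, and is taken to be $0$ if there is no such $y$. It is locally constant in $b$. We say that $f\in\Sc(X)$ \emph{matches} $(f_W)_W$ if $\Orb(f)=\sum_W\Orb(f_W)$.

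\begin{theorem}[Main Theorem]\label{main}
\begin{enumerate}
\item[(i)] Every $f$ matches some $(f_W)$, and every $(f_W)$ is matched by some $f$.
\item[(ii)] Let $E/F$ be unramified, and let $W_0$ be the space with a self-dual lattice. Give volume $1$ to the groups of integral points. Then $1_{X(\fo_F)}$ matches the family which is $1_{Y_{W_0}(\fo_F)}$ for $W_0$ and zero otherwise.
\end{enumerate}
\end{theorem}

The rest of this section derives Theorems \ref{transfer} and \ref{goal} from the Main Theorem.

\subsection{Passing to the Groups}\label{groups}
Let $G'=\mathrm{Res}_{E/F}(\GL_n\times\GL_{n+1})$, where $\GL_n\subset\GL_{n+1}$ is the subgroup fixing the first basis vector $e$ and its dual $e^*$. It contains the diagonal subgroup $H_1=\mathrm{Res}_{E/F}\GL_n$ and the subgroup $H_2=\GL_n\times\GL_{n+1}$. The latter carries the character
$$\eta_2(k_n,k_{n+1})=\eta(\det k_n)^{n-1}\eta(\det k_{n+1})^n.$$

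For $\gamma=(\gamma_n,\gamma_{n+1})\in G'$ put $g=\gamma_n^{-1}\gamma_{n+1}$ and $s=g\bar g^{-1}$. For $\delta\in G_W$ put $s=\delta_n^{-1}\delta_{n+1}$. An element is \emph{regular} if $e$ and $e^*$ are cyclic for $s$. Regular $\gamma$ and $\delta$ \emph{correspond} if their matrices $s$ are conjugate under $\GL_n(E)$. Fix $\alpha\in E\setminus F$, put $n'=n(n+1)/2$, and let
$$\kappa(\gamma)=(\alpha-\bar\alpha)^{-n'}\det(g)^{-n}\det(e,se,\dots,s^ne).$$
For regular $\gamma$ this lies in $F^\times$, by \eqref{kappa} below. The function $\omega=\eta\circ\kappa$ satisfies $\omega(h_1\gamma h_2)=\eta_2(h_2)\omega(\gamma)$. We say that $f'$ \emph{matches} $(f^W)$ if
$$\int_{H_1\times H_2}(\omega f')(h_1\gamma h_2)=\int_{H_W\times H_W}f^W(h\delta h')$$
whenever $\gamma$ corresponds to $\delta\in G_W(F)$.

\begin{proposition}\label{cayley}
The Main Theorem implies Theorem \ref{transfer}. Suppose moreover that $E/F$ is unramified, $\fo_E=\fo_F[\alpha]$, and the residue field of $F$ has more than $n$ elements. Then $1_{G'(\fo_F)}$ matches $(1_{G_{W_0}(\fo_F)},0)$.
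\end{proposition}
\begin{proof}
Let $z=y/\bar y$ with $y\in E^\times$. Let $C$ run over $\gl_{n+1}(F)=F\times X$, or over $\Herm(Ee\oplus W)=F\times Y_W$, subject to $\det(C-\alpha)\neq0$. Put $c(C)=z(C-\alpha)(C-\bar\alpha)^{-1}$, so that $C=\bar\alpha+z(\bar\alpha-\alpha)(c(C)-z)^{-1}$. Consider the maps
$$(h,C,k)\mapsto(h,\,hy(C-\alpha)k),\qquad(h,C)\mapsto(h,\,h\,c(C)),$$
with $h\in H_1$ and $k\in\GL_{n+1}(F)$ in the first, and $h\in H_W$ in the second. They are homeomorphisms onto the open sets $\det(s-z)\neq0$ of $G'$ and $G_W$, and $s=c(C)$ in both. In the first chart
\begin{equation}\label{kappa}
\kappa=(y\bar y)^{-n'}\,\Nm_{E/F}\det(C-\alpha)^{-n}\,\det(k)^{-n}\det(e,Ce,\dots,C^ne).
\end{equation}
So $\omega=\eta(\det k)^n\omega(C)$, where $\omega(C)$ refers to the component of $C$ in $X$.

Integrate a function on a chart over $h$, and over $k$ against $\eta(\det k)^n$. This maps onto the Schwartz functions of $C$, and turns the orbital integrals into $\Orb$, with a parameter in $F$. Matching is preserved under multiplication by a locally constant function of $\ch C$, or of $\ch s$. Hence Theorem \ref{main}(i) gives transfer in both directions within a chart. Any $n+2$ values of $z$ give charts which cover the groups, and we conclude by a partition of unity in $\ch s$.

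In the last assertion both sides vanish unless $\ch s$ is integral. In that case we can choose $z$ such that $\det(s-z)$ is a unit, and take $y$ to be a unit. A point with this $\ch s$ is integral exactly when its coordinates in the chart are. Now apply Theorem \ref{main}(ii).
\end{proof}

The same charts over a global field show that regular double cosets are free, and that those of $G'(F)$ correspond bijectively to those of all the groups $G_W(F)$.

\subsection{Comparison of Trace Formulas}
Let $E/F$ be global, and fix $\alpha\in E\setminus F$. At a split place $v$ we identify $G_W(F_v)$ with $G_v=\GL_n(F_v)\times\GL_{n+1}(F_v)$, and $G'(F_v)$ with $G_v\times G_v$. There $\omega=1$, and a change of variables shows that $f'$ matches
$$\bc(f')(x)=\int_{G_v}f'(xg,g)\,dg.$$
Any $f\in\Sc(G_v)$ equals $\bc(f\otimes e_\cK)$, where $e_\cK$ is the idempotent of a small compact open subgroup $\cK$. If $f$ has regular support, then so does $f\otimes e_\cK$.

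Fix two split places $v_1,v_2$ at which $\Pi$ is unramified. Let $S\supset\{v_1,v_2\}$ be a finite set of places. We require that $E/F$, $\Pi$ and the Whittaker character be unramified outside $S$, and that the last assertion of Proposition \ref{cayley} apply at the inert places outside $S$. Only finitely many $W$ have self-dual lattices at all $v\notin S$, and sums over $W$ will run over these. On each group, $\cK^S$ denotes the product of the hyperspecial subgroups outside $S$. Adelic measures are products of the local ones.

Let $\T$ be the tensor product of the spherical Hecke algebras of $G'$ at the split places outside $S$. On it $\bc$ is a homomorphism, whose kernel we call $\fa$. Through $\bc$, the algebra $\T$ also acts on $\cK^S$-invariant functions on $[G_W]$. Let $\theta_\Pi:\T\to\C$ be the eigencharacter of $\Pi$, and $\fm\supset\fa$ its kernel.

For a test function $f$ let $k_f(x,y)=\sum_\gamma f(x^{-1}\gamma y)$ be its kernel. On $G'$ put
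$$\Phi_{f'}(x)=\int_{[H_2]}k_{f'}(x,h)\eta_2(h)\,dh.$$
The integrand has compact support, as $[H_2]\to[G']$ is proper. If $f'=f'_S\otimes1_{\cK^S}$ and $t\in\T$, then $t\Phi_{f'}=\Phi_{t*f'}$. The function $\Phi_{f'}$ depends on a split component $f'_v$ only through $\bc(f'_v)$. In particular $\fa\Phi_{f'}=0$.

\begin{proposition}\label{geom}
Let $f'$ and $f^W$ be products of matching local functions, equal to $1_{\cK^S}$ outside $S$ and with regular support at $v_1$. Then for all $t\in\T$,
$$\int_{[H_1]}t\Phi_{f'}=\sum_W\int_{[H_W]\times[H_W]}k_{\bc(t)*f^W},$$
and the integrands have compact support.
\end{proposition}
\begin{proof}
Only regular rational double cosets contribute. Their invariants lie in a compact adelic set, so they are finite in number. Their orbit maps are closed immersions, hence proper on adelic points, and this gives compact support. Since $\prod_v\omega_v=1$ on rational points, each side is a finite sum of products of local orbital integrals. These agree term by term.
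\end{proof}

\subsection{Isolating the Parameter}
Let $\cA_\Pi$ be the sum of all subrepresentations isomorphic to $\Pi$ in the space of smooth functions on $[G']$. Let $\cA_W$ be the space of $\cK^S$-invariant cusp forms on $[G_W]$ killed by $\fm$. By (F3) and Chebotarev's theorem, the cuspidal representations which contribute to $\cA_W$ have base change $\Pi$ at almost all places.

Let $G$ be $G'$ or $G_W$, and let $P=MN$ be a standard parabolic subgroup. Let $\cR_M$ be the convolution algebra of finitely supported functions on the lattice $\Lambda_M=M(\A)/M(\A)^1$. By $\hat u(\lambda)=\sum u(m)\lambda(m)$, it is the coordinate ring of the torus of characters $\lambda$ of $\Lambda_M$. For a unitary cuspidal representation $\tau$ of $M(\A)$ put
$$\cE_\tau=I_P(\tau^\vee\otimes\cR_M),$$
where $I_P$ is normalized induction. This is an $\cR_M$-module, with fiber $I_P(\tau\lambda)^\vee$ at $\lambda$.

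By multiplying cusp forms with functions on $\Lambda_M$, we turn $\phi\in\cE_\tau$ into a function on $N(\A)M(F)\bs G(\A)$. It has compact support by (F1). Its sum over $P(F)\bs G(F)$ is a function $\Eis(\phi)\in\Sc([G])$. Every non-zero smooth function $\Phi$ on $[G]$ pairs non-trivially with some $\Eis(\phi)$. Indeed, if $P$ is minimal such that the constant term $\Phi_P$ is non-zero, then $\Phi_P$ is cuspidal along $M$, and (F1) applies.

\begin{proposition}\label{isolate}
Let $\cK=\cK_S\cK^S$ be a compact open subgroup of $G(\A)$. There is $t\in1+\fm$ with the following property.
\begin{enumerate}
\item[(a)] If $G=G'$, then $t\Phi\in\cA_\Pi$ for every $\cK$-invariant function $\Phi$ killed by $\fa$.
\item[(b)] If $G=G_W$, then $t$ acts on $\Sc([G_W])^\cK$ as the orthogonal projection onto $\cA_W^\cK$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (F1), only finitely many pairs $(P,\tau)$, up to twist and counted with multiplicity, have $\cE_\tau^\cK\neq0$. Let $\cE$ be the sum of these $\cE_\tau$, and $\cR$ the product of the corresponding rings $\cR_M$. The adjoint of $t\in\T$ acts on $\cE^\cK$ by the element $\theta(t)\in\cR$ whose value at $(\tau,\lambda)$ is the eigenvalue of $t$ on $I_P(\tau\lambda)$. At a split place, the Satake parameters of $I_P(\tau\lambda)$ and their inverses are integral over $\theta(\T)$. Hence $\cR$ is a finite $\T$-module. Let $\Sigma$ be the finite set of points of $\mathrm{Spec}\,\cR$ above $\fm$. We claim that they are reduced isolated points of $\mathrm{Spec}(\cR/\fa\cR)$.

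Let $G=G_W$. If $P\neq G$, then $M$ has a general linear factor. The Galois representation attached to $I_P(\tau\lambda)$ then contains the direct sum of a constituent and its conjugate dual. This is impossible at a point of $\Sigma$, since the $\tau_i$ are distinct and conjugate self-dual. So $P=G$, and $\cR_G=\C$.

Let $G=G'$. At a point of $\Sigma$ the factors of $\tau\lambda$ are the $\tau_i$ in some order, and $I_P(\tau\lambda)\cong\Pi$. Nearby points are the twists $\tau_iz_i^{\deg}$ with $z_i$ near $1$. Consider one of the two factors of $G'$, and let $u,\bar u$ lie above a split place outside $S$. Take the Hecke operator giving the trace of the Satake parameter at $u$, and subtract the one giving the trace of the inverse Satake parameter at $\bar u$. The difference lies in $\fa$. Its image in $\cR$ is
$$\sum_ia_u(\tau_i)\big(z_i^{\deg u}-z_i^{-\deg u}\big),$$
where $a_u(\tau_i)$ is the Frobenius trace. Its differential at $z=1$ is $2\deg u\sum_ia_u(\tau_i)dz_i$. By linear independence of traces, these differentials span the cotangent space. This proves the claim.

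Thus $\cR/\fa\cR=\C^\Sigma\times\cR'$ with $\fm\cR'=\cR'$. By Nakayama's lemma some $t\in1+\fm$ kills $\cR'$, and so acts as the idempotent of $\C^\Sigma$. A $\cK$-invariant $\Phi$ killed by $\fa$ defines a linear form on $\cE/\fa\cR\cE$. The form defined by $t\Phi$ is its component on $\bigoplus_\Sigma I_P(\tau\lambda)^\vee$. A function is determined by its pairings with all $\Eis(\phi)$, so both assertions follow.
\end{proof}

These properties persist if $t$ is multiplied by an element of $1+\fm$. So one $t$ serves finitely many pairs $(G,\cK)$ at once.

\subsection{The Contribution of the Parameter}
For $f'=f'_S\otimes1_{\cK^S}$, choose $\cK$ fixing $f'$ and put $\Psi(f'_S)=t\Phi_{f'}\in\cA_\Pi$. For a second choice $t'$ we have $t\Phi_{f'}=t't\Phi_{f'}=t'\Phi_{f'}$. So $\Psi$ is a well defined linear map, and it is $G'(F_S)$-equivariant for left translation of $f'_S$.

\begin{proposition}\label{nonzero}
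If $S$ is large enough, then $\Psi\neq0$.
\end{proposition}
\begin{proof}
Write $\Pi=I_P(\tau)$, and consider the form $\mu(\phi)=\int_{[H_2]}\Eis(\phi)\eta_2$ on $\cE_\tau$. Call a form on $\cE_\tau$ \emph{negligible} if it is killed by some $r\in\cR_M$ with $\hat r(1)\neq0$. Finite sums of negligible forms are negligible. We shall find a form $\mu_0\neq0$ which factors through the fiber at $\lambda=1$, such that $\mu-\mu_0$ is negligible. This suffices. Indeed, let $r$ kill $\mu-\mu_0$, let $\mu_0(\phi)\neq0$, and take $S$ so large that some $\cK=\cK_S\cK^S$ fixes $\phi$. The pairing of $t\Phi_{e_\cK}$ with $\Eis(r\phi)$ is then $\mu(\theta(t)r\phi)=\hat r(1)\mu_0(\phi)\neq0$.

Since $\Eis(|\phi|)$ has compact support, we may unfold $\mu=\sum_x\mu_x$. Here $x$ runs over $P(F)\bs G'(F)/H_2(F)$, and with $H_x=H_2\cap x^{-1}Px$,
$$\mu_x(\phi)=\int_{H_x(F)\bs H_2(\A)}\phi(xh)\eta_2(h)\,dh.$$
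In each factor $\GL_m$, the element $x$ is a flag $(U_i)$ in $E^m$. Choose complements $V_{ij}$ to $U_{i-1}\cap\bar U_j+U_i\cap\bar U_{j-1}$ in $U_i\cap\bar U_j$, with $\bar V_{ij}=V_{ji}$. Then $E^m=\bigoplus V_{ij}$ and $U_i/U_{i-1}=\bigoplus_jV_{ij}$. The dimensions of the $V_{ij}$ determine the double coset, so the sum over $x$ is finite. There are three cases.

\emph{Case 1: for some $i$, two of the spaces $V_{ij}$ are non-zero.} The index $j$ defines a proper parabolic subgroup of $M$, with unipotent radical $N'$. The unipotent radical of $H_x$ maps to $N'$. It maps onto $N'$, also on adelic points: for $a:V_{ij}\to V_{ij'}$ with $j'<j$, the element $1+a+\bar a$ lifts $1+a$. So $\mu_x=0$ by cuspidality.

\emph{Case 2: Case 1 does not hold, and $V_{ij}\neq0$ for some $i\neq j$.} Then $\GL_E(V_{ij})$ is a factor of a Levi subgroup of $H_x$. It acts on the blocks $i$ and $j$ by $g$ and $\bar g$, and $\eta_2$ is trivial on it. So $\mu_x$ is built from inner integrals
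$$\int_{[\GL_E(V_{ij})]}\varphi_i(g)\varphi_j(\bar g)\,|\det g|^c\,u(gm)\,dg,$$
with $\varphi_i\in\tau_i^\vee$, $\varphi_j\in\tau_j^\vee$, $u\in\cR_M$, $m\in\Lambda_M$ and a fixed real $c$. Let $y$ generate the image of this group in $\Lambda_M$. The integral equals $\sum_db_d\,\varepsilon^du(y^dm)$, where $\varepsilon>0$ and $b_d$ is the integral of $\varphi_i(g)\varphi_j(\bar g)$ over the fiber of $y^d$. The central characters have finite order, so $b_d$ has a period $d_0$ independent of the vectors. The function $\varphi_j(\bar g)$ lies in $\tau_j\not\cong\tau_i$, so the sum of $b_d$ over a period is zero. Hence $\mu_x$ is killed by the operator $u\mapsto\sum_{0\leq d<d_0}\varepsilon^du(y^d\,\cdot)$, whose value at $\lambda=1$ is positive.

\emph{Case 3: both flags are rational, so $x=1$.} Put $M_2=M\cap H_2$. On $M_2(\A)$ we have $\delta_P^{1/2}=\delta_{P\cap H_2}$. So $\mu_1$ is the integral, over the compact space $(P\cap H_2)(\A)\bs H_2(\A)$, of expressions $\int_{[M_2]}\varphi\,\eta_2\,u$ with $\varphi\in\tau^\vee$. Let $\Gamma$ be a central subgroup of $M_2(\A)$ which maps isomorphically onto a subgroup of finite index in $\Lambda_M$. By Fourier inversion on $\Lambda_M/\Gamma$,
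$$\int_{[M_2]}\varphi\,\eta_2\,u=[\Lambda_M:\Gamma]^{-1}\sum_{\lambda|_\Gamma=1}\hat u(\lambda)\int_{\Gamma\bs[M_2]}\varphi\,\eta_2\,\lambda^{-1}.$$
The terms with $\lambda\neq1$ give negligible forms. Let $\mu_0$ be the form given by $\lambda=1$. Since all the $\tau_i$ are distinguished, its integrand on the compact space is non-zero at the base point for some $\phi$. Cutting $\phi$ down to a small neighborhood of this point in $P(\A)\bs G'(\A)$, we see that $\mu_0\neq0$.
\end{proof}

\begin{lemma}\label{RSunfold}
Passing to Whittaker functions identifies $\cA_\Pi$ with the Whittaker model of $\Pi$. Let $u$ be a place of $E$ above $S$, and let $\Phi\in\cA_\Pi^{\cK^S}$ lie in $(\Pi_{n,u}\otimes\Pi_{n+1,u}^0)\otimes\Pi^u$. If $\Phi$ has compact support on $[H_1]$, then
$$\int_{[H_1]}\Phi=L^S(\tfrac12,\Pi_n\times\Pi_{n+1})\,Z_S(\Phi),$$
where $Z_S$ is the tensor product of the forms $Z$ at the places above $S$.
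\end{lemma}
\begin{proof}
The Fourier expansion of Piatetski-Shapiro and Shalika on the adelic mirabolic subgroup uses only the vanishing of the constant terms at points of that subgroup. By (F5) it therefore holds for a vector whose component at $u$ lies in $\Pi_{m,u}^0$.

In an irreducible summand of $\cA_\Pi$, take a non-zero vector which has this property for both factors. It is a sum of values of its Whittaker function at every $g$ with $g_u=1$, and such $g$ are dense in $[G']$. So the Whittaker coefficient is non-zero on every irreducible summand. Uniqueness of Whittaker models and Proposition \ref{nonzero} give the first assertion.

For the second, let $\cW'$ be the Whittaker coefficient of $\Phi$ along $\GL_{n+1}$ only. For $h\in H_1(\A)$ we have $\Phi(h)=\sum_{\gamma\in N_n(E)\bs\GL_n(E)}\cW'(\gamma h)$. If $\cW'(h)\neq0$ and $(a_1,\dots,a_n)$ is the diagonal part of $h$ in the Iwasawa decomposition, then the divisors of $a_i/a_{i+1}$ and of $a_n$ are bounded below. So for a fixed degree of $\det h$, the support of $\cW'$ is compact modulo $N_n(E)$, and we may unfold degree by degree. For $\mathrm{Re}\,s\gg0$ this gives
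$$\int_{[H_1]}\Phi(h)|\det h|^sdh=\int_{N_n(\A_E)\bs H_1(\A)}\cW_\Phi(h)|\det h|^sdh.$$
The left side is entire. The right side is $L^S(s+\frac12,\Pi_n\times\Pi_{n+1})$ times the local integrals above $S$. Continue to $s=0$, where all the factors are holomorphic.
\end{proof}

\subsection{Choice of Test Functions}
Write $\Pi_{v_i}=\pi_i\boxtimes\pi_i^\vee$, where $\pi_i$ is an irreducible unitary unramified principal series of $G_{v_i}$. By (F4) and (F6), $\pi_i\otimes\pi_i^\vee$ has exactly one non-zero $\GL_n\times\GL_n$-invariant form up to a scalar. Let $J_i(f)$ be its value on $\pi_i(f)$.

\begin{lemma}\label{testfn}
There is $f_1\in\Sc(G_{v_1})$ with regular support and $J_1(f_1)\neq0$.
\end{lemma}
\begin{proof}
The non-regular set is closed and has measure zero, and $J_1\neq0$. So it is enough to show that $J_1$ is a locally integrable function. Write $G=G_{v_1}$, $H=\GL_n(F_{v_1})$ and $\pi_1=I_{P_0}(\chi)$, with $P_0$ a Borel subgroup. Let $\cK_0$ be the standard maximal compact subgroup.

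Harish-Chandra's function $\Xi_G$ is integrable over $H$. Indeed, by \cite[II.1.1]{Wa}, the double coset of $\mathrm{diag}(\varpi^{d_1},\dots,\varpi^{d_n})$ contributes at most $|\varpi|^{\sum|d_i|/2}$ times a polynomial in the $|d_i|$. For $\varphi\in I_{P_0}(\chi)$ we have $\int_{\cK_0}|\varphi(kh)|dk\ll\Xi_G(h)$. So
$$\Theta(g)=\int_H\varphi(gh)\,dh$$
is a locally integrable $H$-invariant section.

It is non-zero for a suitable $\varphi$, because $H$ has a free open orbit on $P_0\bs G$. To see this, take the flags defined by the ordered bases $e_1,\dots,e_n$ and $e_n+e,\dots,e_1+e,e$. An element of $H$ which fixes both preserves two opposite flags, so it is diagonal, and then it is trivial. This holds over any ring, and $\dim P_0\bs G=n^2$.

Let $\Theta'$ be such a section for $\chi^{-1}$. Up to a scalar,
$$J_1(f)=\int_Gf(g)\int_{\cK_0}\Theta(kg)\Theta'(k)\,dk\,dg,$$
and the double integral converges absolutely.
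\end{proof}

We fix this $f_1$. The map $f\mapsto\pi_2(f)$ is onto $\pi_2\otimes\pi_2^\vee$. So we can also fix $f_2\in\Sc(G_{v_2})$ with $J_2(f_2)\neq0$, such that the image of $\pi_2(f_2)$ lies in $\Pi_{n,u}\otimes\Pi_{n+1,u}^0$. Here $u$ is the first place above $v_2$.

\begin{proof}[Proof of Theorem \ref{goal}]
Take $S$ as in Proposition \ref{nonzero}, and put $S_0=S\setminus\{v_1,v_2\}$. The largest $\pi_i\boxtimes\pi_i^\vee$-isotypic quotient of $\Sc(G_{v_i})$ is given by $f\mapsto\pi_i(f)$. Therefore
$$\Psi(f'_S)=\pi_1(\bc f'_{v_1})\otimes\pi_2(\bc f'_{v_2})\otimes\Psi_0(f'_{S_0}),$$
where $\Psi_0:\Sc(G'(F_{S_0}))\to\Pi_{S_0}$ is equivariant and non-zero, hence surjective.

At $v_i$ use the matching functions $f_i\otimes e_\cK$ and $f_i$. At the places of $S_0$ use any matching functions. Apply Proposition \ref{geom} with $t$ as in Proposition \ref{isolate}, and evaluate the left side by Lemma \ref{RSunfold}. We obtain
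\begin{equation}\label{identity}
c\,L^S(\tfrac12,\Pi_n\times\Pi_{n+1})\,Z_{S_0}(\Psi_0(f'_{S_0}))=\sum_W\sum_\varphi\cP(f^W\varphi)\overline{\cP(\varphi)}.
\end{equation}
Here $c$ is a non-zero multiple of $J_1(f_1)J_2(f_2)$, and $\varphi$ runs over an orthonormal basis of $\cA_W^\cK$ for small $\cK$. By (F6), the omitted Euler factors are finite and non-zero.

Assume (1). Some factorizable $f'_{S_0}$ makes the left side of \eqref{identity} non-zero, and it has a transfer by Theorem \ref{transfer}. So $\cP$ is non-zero on some $\cA_W$, which gives (2).

Assume (2). Enlarge $S$ so that $\cP$ is non-zero on $\pi^{\cK^S}$ and $\pi^{\cK^S}\subset\cA_W$. By (F3), the component at $v_i$ of any constituent of $\cA_W$ has the supercuspidal support of $\pi_i$. It equals $\pi_i$, since this principal series is irreducible. So $\cA_W=\pi_1\otimes\pi_2\otimes\mathcal M$, and by (F4) the period factors accordingly, with a factor $\cP_0\neq0$ on $\mathcal M$. At $v\in S_0$, take the idempotent of a small subgroup for $W_v$, and zero for the other local space if there is one. These functions are matched by some $f'_v$. Only $W$ contributes to \eqref{identity}, because a Hermitian space is determined by its localizations. Its contribution is a non-zero multiple of $J_1(f_1)J_2(f_2)\sum|\cP_0(\varphi_0)|^2\neq0$, where $\varphi_0$ runs over an orthonormal basis of the fixed vectors in $\mathcal M$. This gives (1).
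\end{proof}

\section{Proof of the Main Theorem}
From now on $E/F$ is local. The Main Theorem is trivial for $n=0$. We fix $n\geq1$ and assume both of its parts for $n-1$.

\begin{notation}
Let $Y$ be $X$ or one of the $Y_W$. By Notation \ref{herm} we may write $Y=\Herm(W)\times W$ in all cases, where $K=F\times F$ for $X$ and $K=E$ otherwise. Let $H=\Un(W)$. Put $\chi=\eta\circ\det$ for $X$, and $\chi=1$ otherwise.

Let $\cT\subset\Sc(Y)$ be the space of \emph{transferable} functions, that is, those whose orbital integrals also arise from the other side. Let $\cT^\perp\subset\Sc^*(Y)$ be its annihilator.
\end{notation}

Part (i) of the Main Theorem says that $\cT^\perp=0$. The functions $f\circ h^{-1}-\chi(h)f$ have zero orbital integrals, so $\cT^\perp\subset\Sc^*(Y)^{H,\chi}$.

\subsection{Restricting the Support}
\begin{proposition}\label{descent}
Every function supported in $\{q\neq0\}$ is transferable. The identity of Theorem \ref{main}(ii) holds at all regular $(p,\sigma)$ with $|\sigma(1)|\geq1$.
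\end{proposition}
\begin{proof}
Let $q(w_0)=a_0\neq0$. Let $W'$ be $w_0^\perp$ with the form divided by $a_0$. Block matrices identify $\Herm(W)$ with $F\times Y'$, where $Y'=\Herm(W')\times W'$. The norm map of $K$ is a submersion. So on a compact open neighborhood $U$ of $a_0$ there is a continuous map $z:U\to K^\times$ with $z(a)\overline{z(a)}=a/a_0$. For $X$ we take $w_0=(e,a_0e^*)$ and $z(a)=(1,a/a_0)$.

By Witt's theorem, $(h,a,A)\mapsto h(A,z(a)w_0)$ is a homeomorphism
$$H\times_{\Un(W')}(U\times F\times Y')\to\{(A,w)\in Y:q(w)\in U\}.$$
On $U\times F\times Y'$, the function $\omega$ of $Y$ agrees with that of $Y'$. By Lemma \ref{formulas}(a), the invariant is given there by one and the same injection $U\times F\times B_{n-1}\to B_n$ for all $Y$. Hence the orbital integrals of the functions supported above $U$ form the space $\Sc(U\times F)\otimes\Orb(\Sc(Y'))$. As $W$ runs over the Hermitian spaces over $E$ which represent $a_0$, the space $W'$ runs over all those of dimension $n-1$. So the first assertion follows from the induction hypothesis and a partition of unity in $q$.

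In the second assertion, both sides vanish if $|\sigma(1)|>1$. Let $a_0=\sigma(1)$ be a unit. Then $W$ has a self-dual lattice if and only if $W'$ does, and $H(\fo_F)$ is transitive on the lattice vectors with $q=a_0$. So each side is the product of $1_{\fo_F}$ with the corresponding side for $n-1$.
\end{proof}

\subsection{Automorphisms of the Transfer Problem}
\begin{notation}
For $\lambda\in F$ put $\nu_\lambda(A,w)=(A+\lambda ww^*,w)$. For $g\in E[x]$ define, on the open sets where $\det g(A)\neq0$,
$$\rho_g(A,w)=(A,g(A)w)\ \text{ on }Y_W,\qquad\rho_g(A,v,\phi)=(A,v,\phi\,(g\bar g)(A))\ \text{ on }X.$$
Let $R\subset Y$ be the closed set where $\sigma=0$, that is, $\langle A^kw,w\rangle=0$ for all $k\geq0$.
\end{notation}

These maps are equivariant homeomorphisms which preserve $\omega$. For $\nu_\lambda$, this is because it changes the vectors $A^iv$ by a unipotent triangular substitution. The maps they induce on $B_n$ do not depend on $Y$. For $\nu_\lambda$ this is Lemma \ref{formulas}(b), and $\rho_g$ replaces $\sigma$ by $\sigma(g\bar g\,\cdot)$. So composition with any of them preserves matching.

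\begin{proposition}\label{offR}
Every function supported outside $R$ is transferable.
\end{proposition}
\begin{proof}
Let $\sigma\neq0$. On the $F$-vector space $E[x]/p$ the quadratic form $\sigma(g\bar g)$ is non-zero, since its polarization at $(g,1)$ is $\sigma(g+\bar g)$. So $\sigma(g\bar g)\neq0$ for some $g$ prime to $p$. A function supported above a small neighborhood of $(p,\sigma)$ is then $f\circ\rho_g$, with $f$ supported in $\{q\neq0\}$. By Proposition \ref{descent}, $f$ has a transfer. Multiplying by a function of $\ch A$, we may assume that the transfer is supported in the domain of $\rho_g$. Compose it with $\rho_g$.
\end{proof}

By Lemma \ref{integration}, $\Orb(f)$ is integrable on $B_n$. For an integrable function $\Phi$ and $h\in F[x]/p$, put
$$\Phi^\wedge(p,h)=\int\Phi(p,\sigma)\psi(\sigma(h))\,d\sigma.$$
This is defined for almost all $p$. Let $\Nm h$ be the norm of $h$ from $F[x]/p$ to $F$.

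\begin{proposition}\label{fourier}
Put $\epsilon=\eta(-1)^n$ for $X$, and $\epsilon=\gamma(q)$ for $Y_W$. Then almost everywhere
\begin{equation}\label{inversion}
\Orb(\Fou f)^\wedge(p,h)=\epsilon\,\eta(\Nm h)|\Nm h|^{-1}\Orb(f)^\wedge(p,-h^{-1}).
\end{equation}
Consequently $\Fou$ preserves $\cT$.
\end{proposition}
\begin{proof}
Fix a non-zero polynomial $h$ of degree less than $n$. For almost all $A$ the operator $T=h(A)$ is invertible, and $\det T=\Nm h$. We claim that, for such $A$,
$$\int_W\omega\,\Fou f\cdot\psi\circ q_T=\epsilon\,\eta(\det T)|\det T|^{-1}\int_W\omega f\cdot\psi\circ q_{-T^{-1}}.$$
For $Y_W$ this is \eqref{Weil}. For $X$, the function $\omega=\omega(A,v)$ does not depend on $\phi$. By Fourier inversion in $\phi$, the left side is
$$\iint\omega(A,v)f(A,-Tv,\phi)\psi(\phi v)\,d\phi\,dv.$$
Substitute $v\mapsto-T^{-1}v$. Since $T$ commutes with $A$, this multiplies $\omega$ by $\eta(\det(-T))$, which proves the claim.

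Now integrate over $A$ against an arbitrary test function of $\ch A$, supported where $\Nm h\neq0$. By Lemma \ref{integration} we get \eqref{inversion}. This formula determines $\epsilon^{-1}\Orb(\Fou f)$ from $\Orb(f)$, by a linear rule which does not depend on $Y$. It does so almost everywhere, and hence at all regular points. So the operators $\epsilon^{-1}\Fou$ preserve matching.
\end{proof}

\begin{corollary}\label{fixed}
Let $\xi\in\cT^\perp$. Then $\xi$ and $\Fou\xi$ are supported in $R$, and $\nu_\lambda\xi=\xi$ for all $\lambda\in F$.
\end{corollary}
\begin{proof}
The space $\cT^\perp$ is stable under $\Fou$ and $\nu_\lambda$, and its elements are supported in $R$. Let $d_t(A,w)=(A,tw)$. By Theorem \ref{RS}, $d_t$ acts on all of $\cT^\perp$ by one non-zero scalar. Since $\nu_\lambda d_t=d_t\nu_{\lambda t^2}$, the maps $\nu_\lambda$ and $\nu_{\lambda t^2}$ act on it in the same way. So $\nu_{\lambda(t^2-1)}$ acts trivially, for all $\lambda$ and $t$.
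\end{proof}

Thus Theorem \ref{main}(i) is a consequence of the following statement.

\begin{claim}\label{vanish}
Let $\chi$ be a unitary character, and let $\xi\in\Sc^*(Y)^{H,\chi}$ be fixed by all $\nu_\lambda$. If $\xi$ and $\Fou\xi$ are supported in $R$, then $\xi=0$.
\end{claim}

\subsection{Stratification}
Suppose that $\xi\neq0$ is as in the claim. On $R$ the maps $\nu_\lambda$ preserve $\ch A$, by Lemma \ref{formulas}(b). So by Theorem \ref{Loc} we may assume that $\ch A$ equals a fixed polynomial on the support. By Theorem \ref{RS}, $\Fou\xi$ is a non-zero multiple of $\xi$.

The space $\Herm(W)$ is an $F$-form of $\gl_n$. By a \emph{stratum} we mean the set of $F$-points of a geometric conjugacy class with our characteristic polynomial. There are finitely many strata. Centralizers in $\GL_n$ are smooth. So the tangent space of a class at $A$ is $[\gl_n,A]$, and the $H$-orbits in a stratum are open in it. The stabilizer $C_A\subset H$ is unimodular, because it preserves the non-degenerate form $\mathrm{tr}(A[\cdot,\cdot])$ on the quotient of $\gl_n$ by the centralizer of $A$.

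Let $O$ be a stratum of maximal dimension among those which meet the projection of $\supp\xi$. The union $Z$ of the strata of dimension at most $\dim O$ is closed, and $O$ is open in $Z$. So $\xi$ has a non-zero restriction $\xi_O$ to $O\times W$.

\begin{lemma}\label{tangent}
If $(A,w)\in\supp\xi_O$, then $q_T(w)=0$ for every $T\in\Herm(W)$ commuting with $A$.
\end{lemma}
\begin{proof}
The line $A+\lambda ww^*$ lies in $Z$, so it lies in $O$ for small $\lambda$. Hence $ww^*$ is tangent to the class, and $q_T(w)=\mathrm{tr}(Tww^*)=0$.
\end{proof}

\subsection{Handling a single stratum}
A \emph{block} is a Hermitian space $K\otimes D$ with the operator $x$. Here $D=F[x]/\wp^s$ for an irreducible $\wp\in F[x]$, and the form is $\sigma(a\bar b)$ for some linear form $\sigma$ on $D$. By Lemma \ref{blocks}, each $(W,A)$ is an orthogonal sum of blocks $W_j$. The pairs $(\wp_j,s_j)$ depend only on the stratum.

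\begin{lemma}\label{block}
Let $\zeta\neq0$ be a distribution on a block $W$, on which $\{z\in K\otimes D:z\bar z=1\}$ acts by a unitary character. Suppose that $\zeta$ and $\Fou\zeta$ are supported in $\{w\bar w=0\}$. Then $s$ is even, and $\zeta$ is supported in $\wp^{s/2}W$.
\end{lemma}
\begin{proof}
Let $i\leq s$ be maximal with $\supp\zeta\subset\wp^iW$. By Theorem \ref{RS}, $\Fou\zeta$ has the same support. So $\zeta$ is invariant under translation by $(\wp^iW)^\perp=\wp^{s-i}W$, and therefore $2i\leq s$.

Suppose that $2i<s$. The support contains some $w\notin\wp^{i+1}W$, and $w\bar w=0$. So $K\otimes D/\wp$ is not a field. By Hensel's lemma $K\otimes D=D\times D$, and conjugation exchanges the factors. By symmetry we may assume that $\zeta$ is non-zero on the open subset $\wp^iD^\times\times\wp^iD$ of $\wp^iW$. There the equation $ab=0$ says that $b\in\wp^{s-i}D$. So the restriction of $\zeta$ is $\zeta_0\otimes db$, where $db$ is a Haar measure on $\wp^{s-i}D$.

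The homothety $(t,t)$ is the product of $(t,t^{-1})$ and $(1,t^2)$. So in absolute value this restriction is homogeneous of degree $2i\deg\wp$. By Theorem \ref{RS} the degree is $s\deg\wp$, a contradiction.
\end{proof}

\begin{proposition}\label{lagr}
All the exponents $s_j$ of $O$ are even. The distribution $\xi_O$ is supported in $\{(A,w):w\in L_A\}$, where $L_A=\bigoplus_j\wp_j^{s_j/2}W_j$.
\end{proposition}
\begin{proof}
Let $A\in O$ lie in the projection of the support. Frobenius descent on the orbit of $A$ gives a non-zero $\zeta\in\Sc^*(W)^{C_A,\chi}$, which is proportional to $\Fou\zeta$. Apply Lemma \ref{tangent} to the operators which are polynomials in $A$ on $W_j$ and zero on the other blocks. It shows that $\zeta$ and $\Fou\zeta$ are supported in $\{w_j\bar w_j=0\}$. The Fourier transform in the other blocks preserves this condition, so it also holds for the transform of $\zeta$ in $W_j$ alone. Now pair $\zeta$ with test functions on the other blocks, and apply Lemma \ref{block}.
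\end{proof}

\begin{proof}[Proof of Claim \ref{vanish}]
Fix $A\in O$ and put $L=L_A$. This is a free $K$-module with $L^\perp=L$ and $\dim_FL=n$. Let
$$\fn=\{T\in\Herm(W):TL=0\},\qquad\Omega=O\cap(A+\fn).$$
The space $\fn$ has a basis of elements $w_iw_i^*$ with $w_i\in L$. By Lemma \ref{ranks}, $L_A$ depends only on $A$, the set $\Omega$ is Zariski open in $A+\fn$, and $L_{A'}=L$ for all $A'\in\Omega$.

Consider the equivariant map $A'\mapsto(L_{A'},A'|_{L_{A'}})$ on $O$. The $K[x]$-modules $L_{A'}$ are all isomorphic, so by Witt's theorem its image is a single orbit $H/Q$. The map is continuous, since the orbits in $O$ are open. Its fiber over $(L,A|_L)$ is $\Omega$. The group $Q$ is the semidirect product of the centralizer of $A|_L$ in $\GL_K(L)$ with the unipotent radical of the stabilizer of $L$. This radical is isomorphic to $\fn$. Frobenius descent turns $\xi_O$ into a non-zero distribution
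$$\beta\in\Sc^*(\Omega\times W)^{Q,\chi\delta_Q}.$$
By Proposition \ref{lagr}, $\beta$ and $\Fou\beta$ are supported in $\Omega\times L$. Hence $\beta=\beta_0\otimes dw$, where $dw$ is a Haar measure on $L$.

We show next that $\beta_0$ is a Haar measure too. Inside $\{(A',w):A'\in O,\ w\in L_{A'}\}$, let $U_\lambda$ be the open invariant subset where $A'+\lambda ww^*\in O$. Then $\nu_\lambda:U_\lambda\to U_{-\lambda}$ is an equivariant homeomorphism over $H/Q$, and it carries one restriction of $\xi$ to the other. The same therefore holds for $\beta$. Let $w_0\in L$, and suppose that $f$ and $f(\cdot+\lambda w_0w_0^*)$ both lie in $\Sc(\Omega)$. The second function does not change when $w_0$ moves in a small neighborhood in $L$. Testing $\beta$ on the product of $f$ with the characteristic function of this neighborhood, we get
$$\beta_0(f)=\beta_0\big(f(\cdot+\lambda w_0w_0^*)\big).$$
Taking $\lambda$ small, we see that $\beta_0=c(A')\,dA'$ with $c$ locally constant. Taking $\lambda$ arbitrary, we see that $c$ has equal values at points of $\Omega$ which differ by a multiple of some $w_iw_i^*$. Join two points of $\Omega$ by changing one coordinate at a time. As $\Omega$ is Zariski open, the intermediate points lie in $\Omega$ for a dense set of pairs. So $c$ is constant.

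Finally, let $z\in Q$ act by $t\in F^\times$ on $L$, and by $t^{-1}$ on an isotropic complement. It is central in the Levi subgroup and acts on $\fn$ by $t^2$. So $\delta_Q(z)=|t|^{2\dim\fn}$. On the other hand, $z$ multiplies the measure $dA'\,dw$ by $|t|^{2\dim\fn+n}$. Hence $\chi(z)=|t|^n$, which is impossible for unitary $\chi$.
\end{proof}

\subsection{The unit functions}
\begin{proof}[Proof of Theorem \ref{main}(ii)]
We follow \cite{BP}. Take $\psi$ unramified. Both unit functions are fixed by $\Fou$, and $\epsilon=1$ for $X$ and for $Y_{W_0}$. Let $\Phi$ be the difference of their orbital integrals. The group $\mathrm{SL}_2(F)$ acts on measurable functions of $(p,h)$, taken up to null sets, by
$$\varphi(p,h)\mapsto|\Nm(ch+d)|^{-1}\varphi\Big(p,\frac{ah+b}{ch+d}\Big).$$
By \eqref{inversion}, $|\Phi^\wedge|$ is fixed by the Weyl element. By Proposition \ref{descent}, $\Phi$ is supported where $\sigma(1)\in\varpi\fo_F$, with $\varpi$ a uniformizer. So $|\Phi^\wedge|$ is also fixed by $h\mapsto h+b$ for $b\in\varpi^{-1}\fo_F$. These elements generate $\mathrm{SL}_2(F)$, and therefore $|\Phi^\wedge|$ is fixed by $h\mapsto h+b$ for all $b\in F$. Letting $b\to\infty$, the Riemann--Lebesgue lemma gives $\Phi=0$.
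\end{proof}

\section{Lemmas in linear algebra}
To $(p,\sigma)\in B_n$ we attach the rational function $r=\sum_{i\geq0}\sigma(x^i)x^{-i-1}$. Then $pr$ is a polynomial of degree less than $n$, and each such polynomial comes from exactly one $\sigma$. For a point $(A,w)$ we have $r=\langle(x-A)^{-1}w,w\rangle$. After extension of scalars to $E$, the space $Y_W$ becomes $X$. So algebraic identities need only be checked on $X$.

\begin{lemma}\label{formulas}
\begin{enumerate}
\item[(a)] Let $A=\left(\begin{smallmatrix}d&\phi'\\v'&A'\end{smallmatrix}\right)$, and let $(p',r')$ be the invariant of $(A',v',\phi')$. The invariant of $(A,e,ae^*)$ is
$$p=p'\cdot(x-d-r'),\qquad r=a/(x-d-r').$$
This defines a bijection $F^\times\times F\times B_{n-1}\to\{\sigma(1)\neq0\}$ which respects regularity.
\item[(b)] The map $\nu_\lambda$ replaces $(p,r)$ by $\big(p\cdot(1-\lambda r),\ r/(1-\lambda r)\big)$.
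\end{enumerate}
\end{lemma}
\begin{proof}
The formulas in (a) are those for the Schur complement. We recover $a$ and $p'$ from $pr=ap'$, and then $d$ and $r'$ by dividing $p$ by $p'$. The vector $e$ is cyclic for $A$ if and only if $v'$ is cyclic for $A'$, and likewise for $e^*$ and $\phi'$.

For (b), the formula for the determinant of a rank one perturbation gives the first entry. The second follows from $(x-A-\lambda v\otimes\phi)(x-A)^{-1}v=(1-\lambda r)v$.
\end{proof}

\begin{lemma}\label{integration}
There is $c>0$, depending on $Y$, such that for $f\in\Sc(Y)$ the function $\Orb(f)$ is integrable and
$$\int_Y\omega f\cdot(u\circ\inv)=c\int_{B_n}\Orb(f)\,u$$
for every bounded measurable $u$.
\end{lemma}
\begin{proof}
The triples $(x,1,\sigma)$ on $F[x]/p\cong F^n$ form a section of $\inv$. It identifies $\GL_n\times B_n$ with the open subvariety of $X$ on which $v$ is cyclic. The constant volume form of $X$ pulls back to an invariant form which vanishes nowhere. This is a constant multiple of $dh\wedge db$, because an invertible function on an affine space is constant. By extension of scalars, the same relation holds on the regular part of $Y_W$. The non-regular set has measure zero, and Fubini's theorem applies.
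\end{proof}

\begin{lemma}\label{blocks}
For every $A\in\Herm(W)$, the pair $(W,A)$ is an orthogonal sum of blocks.
\end{lemma}
\begin{proof}
The primary components of $W$ over $F[x]$ are orthogonal, so we may assume that the minimal polynomial over $F$ is $\wp^s$. A non-zero Hermitian form has a non-isotropic vector, since $K/F$ is separable. So there is $w$ with $\langle\wp(A)^{s-1}w,w\rangle\neq0$. The form $\sigma(h)=\langle h(A)w,w\rangle$ does not vanish on the minimal ideal of $D=F[x]/\wp^s$. Hence $\sigma(a\bar b)$ is non-degenerate on $K\otimes D$, and $a\mapsto a(A)w$ embeds this block isometrically in $W$. Continue with its orthogonal complement.
\end{proof}

\begin{lemma}\label{ranks}
Let $A$ lie in a stratum $O$ with even exponents, and let $L=L_A$, $\fn$ and $\Omega$ be as above. Then
$$L_A=\sum_{\wp,\,i}\wp(A)^i\ker\wp(A)^{2i}.$$
The set $\Omega$ is Zariski open in $A+\fn$, and $L_{A'}=L$ for all $A'\in\Omega$.
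\end{lemma}
\begin{proof}
On a block of exponent $s$ we have $\wp^i\ker\wp^{2i}=\wp^{\max(i,s-i)}W$. This gives the formula.

Fix $\wp$. The $K[x]$-modules $L$ and $W/L$ are isomorphic. Let $k(i)$ be the dimension over $F$ of the kernel of $\wp(A)^i$ on either of them. For $i'\in\{i,i+1\}$ and even $s$ we have $\min(i+i',s)=\min(i,\frac s2)+\min(i',\frac s2)$. Hence
$$\dim\ker\wp(A)^{i+i'}=k(i)+k(i').$$

Let $A'\in A+\fn$ and $T=\wp(A')$. The operator $A'$ agrees with $A$ on $L$ and on $W/L$. The space $N=\{w:T^iw\in L\}$ has dimension $\dim L+k(i)$. It is mapped by $T^{i+i'}$ into $T^{i'}L$, which has dimension $\dim L-k(i')$. Therefore
$$\dim(N\cap\ker T^{i+i'})\geq k(i)+k(i').$$
So on $A+\fn$, the rank of every power of $\wp(A')$ is maximal at $A$. The set $\Omega$ is the locus where all these ranks are maximal, and so it is Zariski open.

For $A'\in\Omega$, the inequality with $i'=i$ forces $\ker T^{2i}\subset N$. Thus $L_{A'}\subset L$, and the dimensions are equal.
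\end{proof}

\end{document}
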